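# Anyons at a quantum Hall edge and the chiral Luttinger liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a harmonically trapped droplet of 2D anyons in the lowest Landau level, with any statistics parameter $\alpha>0$. Integer values $\alpha=m$ give the Laughlin states. We prove that the edge of the droplet is the chiral Luttinger liquid predicted by Wen. Edge states have the inner products of a chiral boson, the 2D density acts as a 1D current with anomaly $1/\alpha$, and the particles have the correlations of 1D anyons with the same $\alpha$. For Laughlin states the momentum distribution vanishes at its endpoint with exponent $m-1$. All errors are powers of the ratio between the magnetic length and the length probed, uniformly in the particle number. Neither a screening hypothesis nor a spectral gap is assumed.

---

Several inequivalent 1D models go by the name of anyons. Rougerie and Yang [1,2] asked which of them is produced by a dimensional reduction of the 2D theory. For a tight wave-guide without external field they obtained impenetrable bosons, so that the statistics parameter disappears from the limit. Part of their motivation was the edge channel of a fractional quantum Hall sample, where anyons are actually observed [3], and for which they offered the wave-guide only as a toy model.

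For such an edge the expected answer is Wen's chiral Luttinger liquid [4]. Its particle operators are exponentials of a chiral boson, that is, the 1D anyon fields constructed in [5]. For the Laughlin state at filling $1/m$ it predicts the exponent $m$ for the electron propagator and $1/m$ for the quasi-hole propagator. It also predicts a momentum distribution vanishing with the power $m-1$ [4,6], and a tunneling law $I\propto V^m$ [7].

The microscopic derivations [4,8,9] assume that Laughlin's classical plasma screens like a fluid, as does the prediction [10] for the density outside the droplet. To our knowledge this has not been established at the Laughlin couplings (see [11] for recent work on the fluid phase), and the plasma is believed to crystallize for $m\gtrsim70$. Rigorous edge asymptotics exist for $m=1$ [12] and for weakly interacting integer Hall systems [13]. At general coupling, the central limit theorem of Leblé and Serfaty [14] reaches the boundary for test functions of the size of the droplet. It thus describes a fixed number of edge modes. The results on smaller scales [14–16] concern the bulk.

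Here we derive Wen's theory for every $\alpha>0$ and on all scales large compared with the magnetic length. In particular, the thermodynamic limit may be taken before the long-distance limit. The 2D statistics survives the reduction and determines the exponents.

## I. Models and main results

We add a uniform magnetic field to the anyon Hamiltonian of [1] and take an isotropic trap. In suitable units, with $0<B<2$,
$$
H^{\rm 2D}=\sum_{j=1}^N\Big[\Big(-i\nabla_{\mathbf x_j}+\alpha\sum_{k\ne j}\frac{(\mathbf x_j-\mathbf x_k)^\perp}{|\mathbf x_j-\mathbf x_k|^2}-\frac B2\mathbf x_j^\perp\Big)^2+\Big(1-\frac{B^2}4\Big)|\mathbf x_j|^2\Big].
$$
In the anyon gauge and in complex coordinates, consider the normalized state
$$
\Psi_N=Z_N^{-1/2}\prod_{j<k}(z_j-z_k)^\alpha\,e^{-\sum_j|z_j|^2/2}.
$$
If $F$ is a homogeneous symmetric polynomial of degree $k$, then $F\Psi_N$ is an eigenfunction with energy $E_N+\omega k$, where $\omega=2-B$. The closed span $\mathcal L_N$ of these states is the lowest Landau level of anyons [17]. For integer $\alpha=m$, $\Psi_N$ is the Laughlin state and $\mathcal L_N$ is the kernel of its parent interaction [18].

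We allow any $\alpha>0$, identifying $\mathcal L_N$ with the closure of the symmetric polynomials in $L^2(|\Psi_N|^2)$. Let $P$ be the orthogonal projector onto it. The droplet, its mean density and the distance to it are
$$
D=\{|z|\le R\},\quad R=\sqrt{\alpha N},\qquad \mu=\frac{\mathbf 1_D}{\pi\alpha},\qquad d(z)=(|z|-R)_+ .
$$
The magnetic length is of order one. The projected density is $\hat\rho(f)=P\mathcal N(f)P$, where
$$
\mathcal N(f)=X(f)-\int\Big(f+\frac{2-\alpha}8\Delta f\Big)d\mu,\qquad X(f)=\sum_jf(z_j).
$$

The 1D model lives on the Fock space of a chiral boson. This is the completion of $\mathbb C[p_1,p_2,\dots]$ for the inner product with $\|1\|=1$ and $p_n^*=\frac n\alpha\,\partial/\partial p_n$. Its Hamiltonian is $L_0=\alpha\sum_np_np_n^*$.

Write $f_n$ for the Fourier coefficients of $f(Re^{i\vartheta})$. Fix a smooth real function $\theta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. It cuts off wavelengths below the magnetic length. The edge current $J$ and the polynomial $f^+$ are defined by
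$$
J(f)=J^+(f)+J^+(\bar f)^*,\quad J^+(f)=\sum_{n\ge1}\theta(\tfrac nR)f_np_n,\quad f^+(z)=\sum_{n\ge1}\theta(\tfrac nR)f_n\Big(\frac zR\Big)^n .
$$
A quasi-hole at $\zeta\notin D$ is represented by $Q_\zeta=\exp\big(-\sum_n(R/\zeta)^np_n/n\big)$.

As in [4,8], let $U$ be the map which substitutes $\sum_j(z_j/R)^n$ for $p_n$, degree by degree, and multiplies by $\Psi_N$. It sends $J^+(f)$ to $X(f^+)$ and $Q_\zeta$ to $\prod_j(1-z_j/\zeta)$, and
$$
(H^{\rm 2D}-E_N)U=\omega UL_0. \tag{1}
$$

Let $2\le\ell\le R$. An *$\ell$-bump* is a smooth function supported in a disc $B(c,C_0\ell)$ with $c\in D$, such that $|\nabla^kf|\le C_k\ell^{-k}$ for all $k\ge0$. Its support may straddle the edge. An *$\ell$-state* is a Fock vector
$$
F=J^+(f^{(1)})\cdots J^+(f^{(k)})\,Q,\qquad Q=Q_{\zeta_1}\cdots Q_{\zeta_n},
$$
where the $f^{(i)}$ are $\ell$-bumps and $d(\zeta_a)\ge\ell$. Empty products are allowed.

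Throughout, $N\ge N_0$. The threshold $N_0$ and all constants may depend on $\alpha$, on the numbers of factors and on the $C_k$. They never depend on $N$, on $\ell$ or on positions.

**Theorem 1 (Dimensional reduction at the edge).**
*Let $\alpha>0$. For all $\ell$-states $F,F'$ with quasi-hole factors $Q,Q'$, and every $\ell$-bump $f$,*
$$
\big|\langle UF',UF\rangle-\langle F',F\rangle\big|\le C\ell^{-1/10}\|Q\|\,\|Q'\|, \tag{2}
$$
$$
\big\|\hat\rho(f)\,UF-U\,J(f)F\big\|\le C\ell^{-1/10}\|Q\|. \tag{3}
$$

Estimate (3) holds in the norm of the whole space $\mathcal L_N$. Up to the error, the 2D density therefore couples these states to nothing but the chiral boson, and sees only the boundary values of $f$. It realizes the Kac–Moody algebra
$$
[J(f),J(\tilde f)]=\frac1{2\pi i\alpha}\oint_{\partial D} f\,d\tilde f+O(\ell^{-1}).
$$
Since $\langle Q_{\zeta'},Q_\zeta\rangle=(1-R^2/\zeta\bar\zeta')^{-1/\alpha}$, estimate (2) contains the quasi-hole exponent $1/\alpha$.

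The reduction persists when a gate potential drives the edge.

**Corollary 2 (Driven edge).**
*Let $f$ be a real $\ell$-bump and $|t|\le T$. Let $F_t^{(n)}$ be the part with at most $n$ quanta of $e^{-it(\ell L_0/R+J(f))}1$. Then*
$$
\Big\|e^{-it\left(\frac{\ell}{\omega R}(H^{\rm 2D}-E_N)+\hat\rho(f)\right)}\Psi_N-UF^{(n)}_t\Big\|\le\epsilon_n+C_{n,T}\,\ell^{-1/20},
$$
*where $\epsilon_n$ is independent of $N$ and $\ell$, and tends to $0$ as $n\to\infty$.*

We turn to the particles themselves. For $\boldsymbol\zeta,\boldsymbol\zeta'\in\mathbb C^n$, the $n$-body density matrix is
$$
\gamma^{\rm 2D}(\boldsymbol\zeta;\boldsymbol\zeta')=\frac{(N+n)!}{N!}\int_{\mathbb C^N}\Psi_{N+n}(\boldsymbol\zeta,\mathbf z)\overline{\Psi_{N+n}(\boldsymbol\zeta',\mathbf z)}\,d\mathbf z .
$$
We read $(\zeta-z)^\alpha$ as $\zeta^\alpha(1-z/\zeta)^\alpha$, with the principal branch. The string of each anyon thus runs radially outwards. The corresponding correlation function of 1D anyon fields is
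$$
\gamma^{\rm 1D}(\boldsymbol\zeta;\boldsymbol\zeta')=\frac{\prod_{a<a'}(\zeta_a-\zeta_{a'})^\alpha\,\overline{(\zeta'_a-\zeta'_{a'})^\alpha}}{\prod_{a,a'}\big(R-R^3/\zeta_a\bar\zeta'_{a'}\big)^{\alpha}} .
$$
Factors depending only on $\boldsymbol\zeta,\boldsymbol\zeta'$ are given the same branches in both models. Set
$$
\Theta(\zeta)=(\zeta/R)^{R^2}e^{(R^2-|\zeta|^2)/2},\qquad A_{N,n}=\frac{(N+n)!\,Z_N}{N!\,Z_{N+n}}\,(R^2/e)^{nR^2}R^{\alpha n^2}.
$$

**Theorem 3 (2D anyons become 1D anyons).**
*For every $\alpha>0$ and $n\ge1$ we have $C^{-1}\le A_{N,n}\le C$. If all points are at distance at least $\ell\ge1$ from $D$, then*
$$
\frac{\gamma^{\rm 2D}(\boldsymbol\zeta;\boldsymbol\zeta')}{A_{N,n}\prod_a\Theta(\zeta_a)\overline{\Theta(\zeta'_a)}}=\gamma^{\rm 1D}(\boldsymbol\zeta;\boldsymbol\zeta')+O(\ell^{-1/10})\sqrt{\gamma^{\rm 1D}(\boldsymbol\zeta;\boldsymbol\zeta)\,\gamma^{\rm 1D}(\boldsymbol\zeta';\boldsymbol\zeta')}.
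$$

For $n=1$, $\zeta=Re^{(y+ix)/R}$ and $R\to\infty$, the main term is Wen's propagator $(y+y'+i(x-x'))^{-\alpha}$.

For integer $\alpha=m$, let $n_l$ be the occupation of the orbital $z^le^{-|z|^2/2}/\sqrt{\pi l!}$ in $\Psi_{N+1}$. It vanishes for $l>mN$.

**Theorem 4 (Wen's exponent for Laughlin states).**
*For every integer $m\ge2$ and all integers $0\le k\le R/4$,*
$$
n_{mN-k}=\sqrt{2\pi^3}\,A_{N,1}\,R^{1-m}\binom{k+m-1}{k}\Big[1+O\Big(\Big(\frac{k+1}R\Big)^{1/20}\Big)\Big].
$$

The momentum along the edge, measured from its endpoint, is $\kappa=k/R$. For $1/R\ll\kappa\ll1$ the occupation is thus proportional to $\kappa^{m-1}$.

The $k$-th orbital also carries the excitation energy $\omega k$ when a particle is removed. Consequently, for removal at a point of the circle $|z|=R$ itself, the spectral weight below the energy $\omega R\kappa$ is $A_{N,1}\kappa^m/m!$ to leading order in the same range. This is the power behind the law $I\propto V^m$.

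## II. A case for the free boson

We first recall the usual heuristic argument and locate its gap. This section is not used in the proofs.

The norm of $UQ_\zeta$ is given by the partition function of a plasma with a test charge at $\zeta$. If the plasma is a perfect conductor, the method of images gives
$$
\log\|UQ_\zeta\|^2\approx-\alpha^{-1}\log(1-R^2/|\zeta|^2).
$$
Each dyadic scale between $d(\zeta)$ and $R$ contributes a quantity of order one to this expression.

To build the image charge, however, the plasma is displaced and sheared. If it could sustain a shear stress, the work done would also be of order one per scale, and could change the exponent. This is the anisotropy, or angle term, of [14,15]. We need it to be summable over scales, up to the boundary and in the presence of the test charges.

Two observations achieve this. First, a maximum principle shows that the electric potential oscillates at most logarithmically, even across the edge. Second, an elliptical piece of the plasma can be sheared, turned by a right angle, and put back into the hole it came from. The cost is much smaller than its area, whereas a shear stress would yield a gain proportional to the area. Neither argument depends on the phase of the plasma.

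## III. Argument for the main results

Fix points $\zeta_1,\dots,\zeta_n$ with $d_a=d(\zeta_a)\ge1$, and bounded charges $s_a\ge0$. With $g=-\log|\cdot|$, set
$$
\mathcal H=\sum_j|z_j|^2+\alpha\sum_{j\ne k}g(z_j-z_k),\qquad \xi(z)=\sum_a2s_a\log|1-z/\zeta_a| .
$$
Expectations $\mathbb E$, norms $\|\cdot\|_q$ and correlation functions $\rho_k$ refer to the probability measure proportional to $e^{-\mathcal H+X(\xi)}$. Constants may also depend on the bound on the charges.

Let $V=0$ in $D$, and $V=|z|^2-R^2-R^2\log(|z|^2/R^2)$ outside. Then $V\ge d^2$. Define
$$
\nu=\sum_j\delta_{z_j}-\mu,\qquad \phi(z)=2\alpha\sum_j\log|z-z_j|-|z|^2+V(z).
$$
Up to a constant, $\phi=-2\alpha\,g*\nu$. Hence $\Delta\phi=4\pi\alpha\nu$, and $\phi$ is bounded at infinity.

We write $\eta_r=\eta(\cdot/r)$, where $0\le\eta\le1$ is smooth and radial, equals $1$ on $B(0,1)$, and is supported in $B(0,2)$.

### A. Screening from the maximum principle

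The next proof starts from Ameur's identity for Lagrange polynomials [19]. Density and confinement bounds of this type were obtained from subharmonicity by Thoma [20].

**Lemma 5 (The potential is almost flat).**
*Let $c\in D$ and $\lambda(z)=\log(e+|z-c|)$. There are random variables $M$ and $Y\ge1$, with $\mathbb Ee^Y\le C$, such that for all $z\in\mathbb C$*
$$
\int_{B(z,1)}|\phi-M|+|\nu|(B(z,1))\le C(Y+\lambda(z)). \tag{4}
$$
*Moreover $\rho_k(x_1,\dots,x_k)\le C\exp(-\sum_id(x_i)^2/C)$, with $C$ depending also on $k$.*

*Proof.* Put $\phi_j=\phi-2\alpha\log|\cdot-z_j|$ and $u_j=\phi_j-V+\xi$. Given the other particles, $z_j$ has density proportional to $e^{u_j}$. Since $u_j+|\cdot-z|^2$ is subharmonic,
$$
e^{u_j(z)}\le C\int_{B(z,1)}e^{u_j}. \tag{5}
$$
Define
$$
S=\sum_je^{-3\lambda(z_j)}\int e^{-3\lambda(z)+u_j(z)-u_j(z_j)}dz,\qquad Y=\log(e+S).
$$
Exchanging the integration variables $z$ and $z_j$ gives
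$$
\mathbb ES=\int e^{-3\lambda}\int e^{-3\lambda}\rho_1\le C\|\rho_1\|_\infty .
$$
By (5), $u_j(z)\le u_j(z_j)+Y+C\lambda(z)+C\lambda(z_j)$ for all $j$ and $z$. For $z\in D$ we also have $\xi(z_j)-\xi(z)\le C\log(1+|z-z_j|)$, because $d_a\ge1$. Therefore
$$
\phi(z)-C_1\lambda(z)\le\phi_j(z_j)-V(z_j)+Y+C_1\lambda(z_j)\qquad(z\in D).
$$
Let $M$ be the supremum over $D$ of the left side. Then
$$
\phi_j(z_j)\ge M+V(z_j)-Y-C_1\lambda(z_j). \tag{6}
$$

*Upper bound.* For $1\le r\le R$, choose a closed disc $B_r\subset D$ of radius $r$ containing $c$. Let $\lambda_r(z)$ be the mean of $\log|z-y|$ over $y\in B_r$. Then $|\lambda_r-\lambda|\le C(r)$ and $\Delta\lambda_r=2r^{-2}\mathbf 1_{B_r}$. The function $\phi-C_1\lambda_1$ is subharmonic outside $D$ and tends to $-\infty$ at infinity. The maximum principle gives
$$
\phi\le M+C\lambda\quad\text{on }\mathbb C. \tag{7}
$$

*Lower bound.* The subharmonic function $\phi_j+|\cdot-z_j|^2$ is at most $M+C\lambda(z_j)$ on the boundary of $B(z_j,2)$, and hence inside. Its value at the center obeys (6). Comparing the two bounds and using the mean value inequality, we get
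$$
V(z_j)\le Y+C\lambda(z_j),\qquad\int_{B(z_j,2)}|\phi-M|\le C(Y+\lambda(z_j)). \tag{8}
$$
Denote the average over $B(z,1)$ by $\langle\cdot\rangle(z)$. By (8), $\langle\phi\rangle\ge M-C_2(Y+\lambda)$ within distance $1$ of any particle, where we may assume $C_2\ge1$.

Take $r^2=C_2$, which is allowed for $N\ge N_0$. Away from the unit discs around the particles, $\langle\phi+C_2\lambda_r\rangle$ has Laplacian $\langle-4\cdot\mathbf 1_D+2\cdot\mathbf 1_{B_r}\rangle\le0$. This function is continuous and tends to $+\infty$ at infinity. The minimum principle gives $\langle\phi\rangle\ge M-C(Y+\lambda)$ everywhere.

Together with (7), this bounds the first term of (4). The second term is bounded by testing $\Delta(\phi-M)=4\pi\alpha\nu$ against $\eta(\cdot-z)$.

*Densities.* Let $n(z)$ be the number of particles in $B(z,1)$, and let $c$ be the point of $D$ closest to $z$. By (4) and the first bound in (8),
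$$
n(z)\le CY\,\mathbf 1\{Y\ge d(z)^2/2-C\}.
$$
Using (5) in each variable gives $\rho_k(x_1,\dots,x_k)\le C^k\,\mathbb E\prod_in(x_i)$. For $k=1$, Jensen's inequality yields
$$
\|\rho_1\|_\infty\le C\log(e+C\|\rho_1\|_\infty).
$$
Since $\|\rho_1\|_\infty$ is finite, it is bounded by a constant. Thus $\mathbb Ee^Y\le C$, and Hölder's inequality gives the bound on $\rho_k$. ∎

We use the lemma in three ways.

- *Counting.* Let $k^\sharp(x,y)$ be the supremum of $|k|$ on $B(x,1)\times B(y,1)$. By (4),
$$
\Big|\iint k\,d\nu\,d\nu\Big|\le C\iint k^\sharp(x,y)\,(Y+\lambda(x))(Y+\lambda(y))\,dx\,dy .
$$
- *Integration by parts.* If $k$ is smooth with compact support, the same bound holds with $(\Delta_x\Delta_yk)^\sharp$ in place of $k^\sharp$. Both bounds have analogues for single integrals.
- *Small functions.* Expanding moments in correlation functions gives
$$
\int|f|^qe^{-\epsilon d^2}\le C_{q,\epsilon}\,\ell^{-q}\ \text{ for all }q\in\mathbb N,\ \epsilon>0\quad\Longrightarrow\quad\|X(f)\|_q\le C_q/\ell\ \text{ for all }q. \tag{9}
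$$

We write $Z\lesssim a$ if, for every $q<\infty$, $\|Z\|_q$ is at most $C_qa$ times a power of the logarithm of the main length in the statement. That length is $w$, $L$ or $2+\ell$.

### B. Vanishing of the shear stress

Write $u=x-y$. For $r\ge1$, define the local shear stress
$$
\tau_r[f]=\iint_{x\ne y}f(x)\,\frac{\bar u}u\,\eta_r(u)\,d\nu(x)\,d\nu(y).
$$

**Lemma 6 (Local isotropy).**
*If $r$ is large, $w=r^{15}$ and $B(c,4w)\subset D$, then $\tau_r[\mathbf 1_{B(c,w)}]\lesssim w^2/r^2$.*

*Proof.* Set $b=r^3$ and $t=r^{-4}$, and fix $\varepsilon\in\{\pm1,\pm i\}$. In coordinates centered at $c$, let
$$
S_tu=u\cosh t+\varepsilon\bar u\sinh t,\qquad\Phi u=iS_tu .
$$
These maps preserve area. They satisfy $S_tS_{t'}=S_{t+t'}$ and $S_t(iu)=iS_{-t}u$, so $|S_{t/2}\Phi u|=|S_{t/2}u|$.

Choose a smooth function $0\le\chi\le1$ of $|S_{t/2}x|$, equal to $1$ below $w$ and to $0$ above $w+b$, with $|\nabla^k\chi|\le Cb^{-k}$. Then $\chi\circ\Phi=\chi$. The layer $\mathcal A=\{||S_{t/2}x|-w|\le10b\}$ is $\Phi$-invariant and has area $O(wb)$.

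Independently for each particle $x$, move it to $\Phi x$ with probability $\chi(x)$, and otherwise leave it in place. This Markov kernel preserves both Lebesgue measure and $\mu$. Let $W$ be the change of $\mathcal H-X(\xi)$, averaged over the moves at fixed initial configuration. Invariance of Lebesgue measure and Jensen's inequality give
$$
\mathbb Ee^{-W}\le1,\qquad\text{hence}\qquad W_-\lesssim1. \tag{10}
$$

In $D$, the trap is $-2\alpha\,g*\mu$ up to a constant. Invariance of $\mu$ therefore gives $W=\alpha I_1+2\alpha I_2-I_3$, where
$$
\begin{aligned}
I_1&=\iint_{x\ne y}\chi(x)\chi(y)\,[g(\Phi u)-g(u)]\,d\nu\,d\nu,\\
I_2&=\iint_{x\ne y}\chi(x)(1-\chi(y))\,[g(\Phi x-y)-g(x-y)]\,d\nu\,d\nu,\\
I_3&=\int\chi\,(\xi\circ\Phi-\xi)\,d\nu .
\end{aligned}
$$

*The term $I_3$.* On $B(c,2w)$ we have $|\nabla^k\xi|\le Cw^{-k}$ for $k\ge1$. Integration by parts gives $I_3\lesssim w/b$.

*The term $I_2$.* Split $g=g\eta_b+g(1-\eta_b)$. In the first part $x\in\mathcal A$, and $y$ is within $2b$ of $x$ or of $\Phi x$. Counting gives a contribution $\lesssim wb^3$. The singularity of $g$ costs only a logarithm. Indeed $\rho_2\le C$, so the probability that $|z_j-z_k|\le\delta$ or $|\Phi z_j-z_k|\le\delta$, for some $k\ne j$ with $z_j\in\mathcal A$, is at most $Cwb\delta^2$.

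Call $k(x,y)$ the kernel of the second part. It is smooth, and restoring its diagonal costs $\lesssim wb$. As a function of $y$ it is harmonic outside $\mathcal A$ and tends to zero at infinity, which justifies integration by parts. Furthermore
$$
|\Delta_x\Delta_yk|\le C\log w\;\frac{\mathbf 1_{\mathcal A}(y)}{b^2}\Big(\frac{\mathbf 1_{\mathcal A}(x)}{b^2}+\frac{\mathbf 1_{|x|\le2w}}{(b+|x-y|)^2}+\frac{\mathbf 1_{|x|\le2w}}{(b+|\Phi x-y|)^2}\Big).
$$
Altogether $I_2\lesssim wb^3+w^2/b^2$.

*The term $I_1$.* The function
$$
g(\Phi u)-g(u)=-\log\Big|\cosh t+\varepsilon\frac{\bar u}u\sinh t\Big|=-t\,\mathrm{Re}\Big(\varepsilon\frac{\bar u}u\Big)+O(t^2)
$$
has $k$-th derivatives bounded by $Ct|u|^{-k}$. Split the kernel with $\eta_r(u)$. For the long-range part, $|\Delta_x\Delta_y|$ of the kernel is at most
$$
Ct\,\mathbf 1_{|u|\ge r}\big(|u|^{-2}+b^{-2}\mathbf 1_{\mathcal A}(x)\big)\big(|u|^{-2}+b^{-2}\mathbf 1_{\mathcal A}(y)\big)
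$$
on $B(c,2w)^2$, and zero elsewhere. Its contribution is $\lesssim tw^2/r^2$.

In the short-range part, $\chi(x)\chi(y)=\mathbf 1_{B(c,w)}(x)$ except for $x$ in a set of area $O(tw^2+wb)$. Counting then gives
$$
I_1+t\,\mathrm{Re}\big(\varepsilon\tau_r[\mathbf 1_{B(c,w)}]\big)\lesssim tw^2/r^2+tr^2(tw^2+wb).
$$

With our parameters, all the errors are $\lesssim r^{24}=tw^2/r^2$. By (10), the positive part of $\mathrm{Re}(\varepsilon\tau_r[\mathbf 1_{B(c,w)}])$ is $\lesssim w^2/r^2$. The four choices of $\varepsilon$ give the claim. ∎

For a smooth $v:\mathbb C\to\mathbb C$, define
$$
T[v]=\iint k_v\,d\nu\,d\nu,\qquad k_v(x,y)=\frac{v(x)-v(y)}{x-y},\qquad k_v(x,x)=\partial v(x).
$$

**Lemma 7 (Anisotropy up to the boundary).**
*Let $L\ge2$ and $d(c)\le2L$. If $v$ is supported in $B(c,L)$ and $|\nabla^kv|\le L^{1-k}$ for $k\le3$, then $T[v]\lesssim L^{2-2/19}$.*

*Proof.* Enlarging the disc, we may assume that $L$ is large. Put $r=L^{1/19}$ and $w=r^{15}$. We show that every contribution is $\lesssim L^2/r^2$.

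For $s=r,2r,4r,\dots$, the kernel $k_v(\eta_{2s}-\eta_s)(u)$ is supported on a set of measure $O(L^2s^2)$. Applying $\Delta_x\Delta_y$ gives $O(s^{-4}+L^{-1}s^{-3})$. Integrating by parts and summing over $s$ bounds the long-range part of $T[v]$.

For $|u|\le2r$ we have
$$
k_v(x,y)=\partial v(x)+\bar\partial v(x)\frac{\bar u}u\mathbf 1_{u\ne0}+O(r/L).
$$
By counting, the remainder contributes $\lesssim Lr^3$. The kernel $\partial v(x)\eta_r(u)$ is smooth, and contributes $\lesssim L^2/r^2$ by integration by parts.

There remains $\tau_r[f]$ with $f=\bar\partial v$. Replacing $f$ by its average over discs of radius $w$ costs $\lesssim r^2Lw=L^2/r^2$, by counting. After this replacement we have
$$
\frac1{\pi w^2}\int f(c')\,\tau_r[\mathbf 1_{B(c',w)}]\,dc' .
$$
Lemma 6 handles the centers with $B(c',4w)\subset D$. For every other center, counting gives $\tau_r[\mathbf 1_{B(c',w)}]\lesssim r^2w^2$.

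The centers within $4w$ of $\partial D$ fill an area $O(Lw)$, and so contribute $\lesssim r^2Lw$. If $d(c')>4w$, the integrand vanishes unless $B(c',w)$ contains a particle. This event has probability at most $Ce^{-w^2/C}$, and Hölder's inequality finishes the proof. ∎

### C. A Ward identity

We now use the loop equation of the plasma [21], for two kinds of test functions. In both cases $\Lambda(z)=\ell+|z-c|$.

- **(a)** $c\in D$, $2\le\ell\le R$, and $|\nabla^kf|\le C\ell\Lambda^{-1-k}$ for $k\le5$. This includes the $\ell$-bumps.
- **(b)** $c$ is one of the points $\zeta_a$, $\ell=d(c)$, and $f=\overline{\mathrm{Log}(1-z/c)}$.

Set
$$
v=\bar\partial f\,\prod_a\big(1-\eta_{d_a/4}(z-\zeta_a)\big),\qquad D_v=\sum_jv(z_j)\partial_{z_j},
$$
with $\bar\partial f=1/(\bar z-\bar c)$ in case (b). The field $v$ equals $\bar\partial f$ on $\{d\le1/2\}$, and $|v|\le C/\ell$.

**Lemma 8 (Ward identity).**
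*There is a random variable $\mathcal R\lesssim\ell^{-2/19}$ such that, for any function $F(z_1,\dots,z_N)$ and at almost every point where it is differentiable,*
$$
\big(\mathcal N(f)-X(f^+)\big)F=D_vF-e^{\mathcal H}\sum_j\partial_{z_j}\big(v(z_j)Fe^{-\mathcal H}\big)+\mathcal RF. \tag{11}
$$
*Let $h=\mathrm{Log}(1-z/\zeta_a)$ for some $a$. In case (a) we also allow $h=\tilde f^{\,+}$, with $\tilde f$ an $\ell$-bump. Then*
$$
D_vX(h)-\sum_{n\ge1}\frac n\alpha f_{-n}h_n\lesssim\ell^{-1}. \tag{12}
$$

*Proof.* **The identity.** Let $\mathcal C(z)=\frac1\pi\int_D\frac{v(y)}{z-y}dy$. We have $\alpha\int\frac{d\mu(y)}{z-y}=\bar z-\partial V(z)$. Inserting $\sum_j\delta_{z_j}=\nu+\mu$, we find
$$
\begin{aligned}
e^{\mathcal H}\sum_j\partial_{z_j}\big(v(z_j)e^{-\mathcal H}\big)&=X(\partial v)+\alpha\sum_{j<k}k_v(z_j,z_k)-X(\bar zv)\\
&=\Big(1-\frac\alpha2\Big)X(\partial v)+\frac\alpha2T[v]-X(\mathcal C+v\,\partial V)-\int\bar zv\,d\mu .
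\end{aligned}
$$
Stokes' formula gives $\int\bar zv\,d\mu=Nf_0-\int f\,d\mu$, and $\partial v=\Delta f/4$ on $D$. Hence (11) holds with
$$
\mathcal R=\Big(1-\frac\alpha2\Big)\int\partial v\,d\nu+\frac\alpha2T[v]+X(\mathsf e),\qquad \mathsf e=f-f_0-f^+-\mathcal C-v\,\partial V .
$$

**The first two terms of $\mathcal R$.** Let $v^0=\bar\partial f$ in case (a). In case (b), let $v^0$ be $\bar\partial f$ times the cutoff factor at $c$. Then $|\nabla^kv^0|\le C\Lambda^{-1-k}$, and $\Lambda\ge\max(\ell,d)$.

Decompose $v^0$ into dyadic annuli around $c$, and expand the product of the remaining cutoffs. Each additional term is supported in some disc $B(\zeta_a,d_a/2)$ and varies on the scale $d_a$. We obtain a locally finite sum $v=\sum_iv_i$ with
$$
\mathrm{supp}\,v_i\subset B(c_i,L_i),\quad L_i\ge2,\quad d(c_i)\le2L_i,\quad|\nabla^kv_i|\le\frac{CL_i^{-k}}{\max(L_i,\ell)}. \tag{13}
$$
Boundedly many $L_i$ lie in each dyadic interval. Lemma 7 gives
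$$
\|T[v]\|_q\le C\sum_i\frac{L_i^{1-2/19}(\log L_i)^C}{\max(L_i,\ell)},
$$
so $T[v]\lesssim\ell^{-2/19}$. Integration by parts in each piece gives $\int\partial v\,d\nu\lesssim1/\ell$.

**The term $X(\mathsf e)$.** We check the hypothesis of (9). By the Cauchy–Pompeiu formula,
$$
\mathcal C=f-\sum_{n\ge0}f_n(z/R)^n\ \text{ in }D,\qquad\mathcal C=\sum_{n<0}f_n(z/R)^n\ \text{ outside }D.
$$
The function $(v-v^0)\partial V$ is $O(d/\ell)$ and is supported in the discs $B(\zeta_a,d_a/2)$. It satisfies the hypothesis of (9), so we may replace $v$ by $v^0$ in $\mathsf e$.

In case (b), $\mathsf e=0$ in $D$. Outside $D$, with $z^*=R^2/\bar z$,
$$
\mathsf e(z)=f(z)-f(z^*)-v^0(z)\,\overline{(z-z^*)},\qquad|z-z^*|\le2d(z).
$$
If $|z-z^*|\le|z^*-c|/4$, Taylor's formula gives $|\mathsf e|\le Cd^2/|z^*-c|^2$. This suffices, because
$$
|z^*-c|\ge\max\Big(\ell,\frac12\Big|\frac{Rz}{|z|}-c\Big|\Big),\qquad\oint_{\partial D}\frac{|dy|}{|y-c|^2}\le\frac\pi\ell .
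$$
In the remaining region, $d\ge\ell/8$, $|z-c|\le10d$ and $|\mathsf e|\le C(d+|\log|z-c||)$. The Gaussian weight makes its contribution exponentially small in $\ell$.

In case (a), write $z=Re^{(y+ix)/R}$ and $f_\partial(x)=f(Re^{ix/R})$. On the circle $|f_\partial''|\le C\ell\Lambda^{-3}$, so $\|f''_\partial\|_{L^q(dx)}\le C/\ell$ for all $q\ge1$. For $y>0$, Taylor's formula gives
$$
f-\bar\partial f\,\partial V=f_\partial(x)-iyf'_\partial(x)+O\big(e^{Cy}\ell\,\Lambda(Re^{ix/R})^{-3}\big).
$$
Apart from this remainder, $\mathsf e(\cdot,y)$ is obtained from $-f''_\partial$ by the following Fourier multiplier in $k=n/R$:
$$
\frac{1+ky-\theta(k)e^{ky}}{k^2}\quad(y>0),\qquad\frac{(1-\theta(k))e^{ky}}{k^2}\quad(y<0).
$$
The $H^1(\mathbb R)$ norms of these multipliers are at most $Ce^{3y}$ and $Ce^{y/2}$ respectively. An $H^1$ multiplier has an integrable convolution kernel. By periodization it is bounded on each $L^q$ of the circle, uniformly in $R$. Since $y\le d$ outside $D$, integration in $y$ verifies the hypothesis of (9).

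**Proof of (12).** We have $D_vX(h)=X(vh')$. Stokes' formula gives
$$
\int vh'\,d\mu=\frac1{2\pi i\alpha}\oint_{\partial D}f\,dh=\sum_{n\ge1}\frac n\alpha f_{-n}h_n .
$$
It remains to bound $\int vh'\,d\nu$.

Suppose first that $h$ is a logarithm. On the support of $v$, $h'$ equals $(1-\eta_{d_a/8}(z-\zeta_a))/(z-\zeta_a)$. Decompose this function dyadically into pieces of radius $L'_j\ge2$ and size $O(1/L_j')$. By (13) and integration by parts, the product of the $j$-th piece with $v_i$ contributes at most $C\log L'_j/(L'_j\max(L_i,\ell))$ in $\|\cdot\|_q$. The double sum is $\lesssim1/\ell$.

Suppose next that $h=\tilde f^{\,+}$. Every $\ell$-bump satisfies
$$
|\tilde f_n|\le C_k(\ell/R)(1+|n|\ell/R)^{-k}\quad\text{for all }k. \tag{14}
$$
As $h$ has degree at most $2R$, this gives $|h^{(k)}|\le C\ell^{-k}e^{2d}$. Split $vh'$ with a smooth radial cutoff equal to $1$ on $D$ and to $0$ for $d\ge1/2$. The outer part is $O(\Lambda^{-2}e^{2d})$ and is covered by (9). The Laplacian of the inner part is $O(\Lambda^{-2})$ in the layer $0<d<1/2$. In $D$ it equals $h'\Delta v+4h''\bar\partial v=O(\ell^{-1}\Lambda^{-3})$. Integration by parts again gives $\lesssim1/\ell$. ∎

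### D. Coherent states

Let $\sigma,\sigma'\in\mathbb R^n$ be bounded, with $s=(\sigma+\sigma')/2\ge0$ componentwise. Define
$$
\mathcal M(\sigma,\sigma')=\int|\Psi_N|^2\prod_{a,j}\Big(1-\frac{z_j}{\zeta_a}\Big)^{\sigma_a}\overline{\Big(1-\frac{z_j}{\zeta_a}\Big)^{\sigma'_a}},
$$
$$
\Gamma(\sigma,\sigma')=\sum_{a,a'}\sigma_a\sigma'_{a'}\sum_{k\ge1}\frac1{\alpha k}\Big(\frac{R^2}{\zeta_a\bar\zeta_{a'}}\Big)^k .
$$
The form $\Gamma$ is Hermitian and nonnegative, and $e^\Gamma$ is the Fock space counterpart of $\mathcal M$.

**Lemma 9 (Overlaps).**
*If all $d_a\ge\ell\ge1$, then*
$$
\mathcal M(s,s)=e^{\Gamma(s,s)+O(\ell^{-1/10})},\qquad\mathcal M(\sigma,\sigma')=e^{\Gamma(\sigma,\sigma')}+O(\ell^{-1/10})\,e^{\Gamma(s,s)} .
$$

*Proof.* Apply Lemma 8 in case (b), with $c=\zeta_a$ and with $F$ the product in the definition of $\mathcal M$. Note that $|F|=e^{X(\xi)}$ and $\mathcal N(f)F=\partial F/\partial\sigma'_a$.

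Integrate (11) against $|\Psi_N|^2$. The total derivative contributes only through the jumps of $F$ across the rays $[1,\infty)\zeta_{a'}$. By Lemma 5, these terms are bounded by
$$
C\mathcal M(s,s)\int_{\rm rays}|v|\rho_1\le C\mathcal M(s,s)/d_a .
$$
By (12), $D_vF/F$ equals $\partial\Gamma/\partial\sigma_a'$ up to an error $\lesssim1/d_a$. Since $2/19>1/10$, the logarithms can be absorbed, and
$$
\Big|\frac{\partial}{\partial\sigma'_a}\big(e^{-\Gamma}\mathcal M\big)\Big|\le Cd_a^{-1/10}\,|e^{-\Gamma}|\,\mathcal M(s,s). \tag{15}
$$
Complex conjugation gives the same bound for $\partial/\partial\sigma_a$. In (15), the other points need only be at distance at least $1$ from $D$.

Along the path $\sigma=\sigma'=ts$, $0\le t\le1$, inequality (15) bounds the logarithmic derivative of $e^{-\Gamma}\mathcal M$. This proves the first claim.

Next put $\delta=(\sigma-\sigma')/2$ and follow the path $(s+t\delta,s-t\delta)$. Along it, $\mathrm{Re}\,\Gamma=\Gamma(s,s)-t^2\Gamma(\delta,\delta)$ is nonincreasing. Integrating (15) and multiplying by the final value of $e^\Gamma$ proves the second claim. ∎

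By convexity, the error factor satisfies
$$
e^{\Gamma(s,s)}\le e^{\Gamma(\sigma,\sigma)/2}\,e^{\Gamma(\sigma',\sigma')/2}. \tag{16}
$$

### E. Proofs of Theorem 1 and Corollary 2

Let $F$ be an $\ell$-state, and take $s_a=1$ at its quasi-holes. For any random variable $Z$ we then have $\|Z\,UQ\|=\|Z\|_2\|UQ\|$. Lemma 9 gives $\|UQ\|\le C\|Q\|$.

*A bound on $X(f^+)$.* Let $f$ be an $\ell$-bump. In $D$, the Cauchy integral $\frac1{2\pi i}\oint_{\partial D}\frac{f(y)\,dy}{y-z}$ equals $\sum_{n\ge0}f_n(z/R)^n$. By (14), its $k$-th derivative there is $O(\ell^{-k})$. Outside $B(c,2C_0\ell)$ it is holomorphic across $\partial D$, with $k$-th derivative $O(\ell\Lambda^{-1-k})$.

Extend it smoothly from $D$ near $c$, on the scale $\ell$. The extension constants are uniform because $R/\ell\ge1$. We obtain a function $f^{\rm hol}$ of type (a) which agrees with the Cauchy integral on $D$.

For $f^{\rm hol}$ the field $v$ vanishes on $D$. Hence $\mathcal C=0$, and $v\,\partial V$ satisfies the hypothesis of (9) by Taylor's formula. The estimate on $\mathsf e$ in Lemma 8 therefore gives
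$$
X(f^+)-\mathcal N(f^{\rm hol})\lesssim1/\ell . \tag{17}
$$
Moreover $\mathcal N(f^{\rm hol})=\int f^{\rm hol}d\nu\lesssim1$, by dyadic decomposition and integration by parts. Thus $X(f^+)\lesssim1$, and $\|UF\|\le C(\log\ell)^C\|Q\|$.

*Proof of (3).* We prove it for every $f$ of type (a). Apply (11) to the polynomial $UF/\Psi_N$, and multiply by $\Psi_N$. The total derivative is then square integrable, since all the other terms are. Integration by parts shows that it is orthogonal to $G\Psi_N$ for every symmetric polynomial $G$, because $\partial_{z_j}\bar G=0$. Hence $P$ annihilates it.

Both $D_v$ and $\sum_nf_{-n}p_n^*$ are derivations. By (12), their actions on each factor of $F$ agree up to an error $\lesssim1/\ell$. Inserting $\theta(n/R)$ in the sum in (12) changes it by $O(1/\ell)$. Indeed $n|h_n|\le C$, and $\sum_{n>R}|f_{-n}|\le C\|f_\partial''\|_{L^1}$.

Hölder's inequality now gives
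$$
\|\hat\rho(f)UF-UJ(f)F\|\le C\ell^{-2/19}(\log\ell)^C\|Q\|, \tag{18}
$$
which implies (3).

*Proof of (2).* Let $f$ be an $\ell$-bump, and apply (18) to $\overline{f^{\rm hol}}$, for which $J(\overline{f^{\rm hol}})=J^+(f)^*$. Together with (17), this gives
$$
\langle UJ^+(f)F',UF\rangle=\langle UF',UJ^+(f)^*F\rangle+O(\ell^{-1/10})\|Q\|\,\|Q'\| .
$$
By (14), $J^+(f)^*F$ is a combination of $\ell$-states with bounded coefficients. These states have the same $Q$ and no more factors than $F$.

The Fock inner product obeys the same recursion without error. By induction on the total number of factors $J^+$, we are reduced to $F=Q$ and $F'=Q'$. That case is Lemma 9 combined with (16). ∎

*Proof of Corollary 2.* The 1D solution is $a(t)\exp J^+(f^t)$, where $|a(t)|\le1$ and
$$
f^t(z)=-i\int_0^tf(e^{-it'\ell/R}z)\,dt' .
$$
This is an $\ell$-bump, with constants depending on $T$. The component with $n$ quanta therefore has norm at most $C^n/\sqrt{n!}$.

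It follows that $F^{(n)}_t$ solves the 1D Schrödinger equation up to a finite combination of $\ell$-states, whose norm tends to zero as $n\to\infty$. By (1), (2) and (3), $UF_t^{(n)}$ solves the 2D equation up to this norm plus $C_{n,T}\ell^{-1/20}$. At fixed $N$ the operator $\hat\rho(f)$ is bounded, so Duhamel's formula applies and gives the claim. ∎

### F. Proofs of Theorems 3 and 4

*Proof of Theorem 3.* Take exponents $(\sigma,\sigma')=(\alpha,0)$ at the points of $\boldsymbol\zeta$, and $(0,\alpha)$ at those of $\boldsymbol\zeta'$. By the definitions, the left side of the asserted formula is exactly $\gamma^{\rm 1D}e^{-\Gamma}\mathcal M$. The formula follows from Lemma 9 and (16).

A direct computation gives
$$
A_{N,n}=A_{N,1}\cdots A_{N+n-1,1}\,(1+O(1/N)),
$$
so it remains to bound $A_{N,1}$. Let $\rho$ be the density of $\Psi_{N+1}$. By the first claim of Lemma 9, $A_{N,1}$ is comparable to the value of $\rho$ at $|z|=R+1$. Lemma 5 bounds this value from above.

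For the lower bound, take a disc $B(c,2L)\subset D$ tangent to $\partial D$. Lemma 5 and integration by parts give
$$
\int\eta_L(z-c)\,\rho(z)\,dz\ge L^2/\alpha-C\log L .
$$
Fix $L$ large. Then $\rho\ge1/C$ at some radius between $R-4L$ and $R$.

The function $\rho\,e^{|z|^2}$ is a positive mixture of the log-subharmonic functions $\prod_j|z-z_j|^{2\alpha}$. Its logarithm is therefore subharmonic, and it is radial. Hence
$$
\log\rho+|z|^2-R^2-R^2\log(|z|^2/R^2)
$$
is a convex function of $R\log(|z|/R)$. It is at most $C$ at radius $R-5L$, and at least $-C$ at the radius just found. By convexity it is at least $-C'$ at radius $R+1$. ∎

*Proof of Theorem 4.* Take $\sigma=(m,0)$ and $\sigma'=(0,m)$. Rotation invariance gives
$$
\mathcal M=\sum_kc_k\big(R^2/\zeta_1\bar\zeta_2\big)^k,
$$
with coefficients independent of the points. Compare this with the expansion of $\gamma^{\rm 2D}$ in orbitals. Stirling's formula gives, for $k\le R/4$,
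$$
n_{mN-k}=\pi A_{N,1}R^{-m}c_k\frac{(R^2-k)!\,e^{R^2}}{R^{2(R^2-k)}}=\sqrt{2\pi^3}A_{N,1}R^{1-m}c_k\Big[1+O\Big(\frac{(k+1)^2}{R^2}\Big)\Big].
$$

To compute $c_k$, set $K=k+2$ and $x=1-1/K$. Choose $\zeta_2=R/\sqrt x$ and $\zeta_1=e^{i\vartheta}\zeta_2$, with $|\vartheta|\le\pi$. Then $d_a\ge R/(2K)\ge1$, and
$$
e^{\Gamma(\sigma,\sigma')}=(1-xe^{-i\vartheta})^{-m},\qquad e^{\Gamma(s,s)}=(1-x)^{-m/2}|1-xe^{i\vartheta}|^{-m/2}.
$$
Lemma 9 gives
$$
\big|\mathcal M-(1-xe^{-i\vartheta})^{-m}\big|\le C(K/R)^{1/10}K^m(1+K|\vartheta|)^{-m/2}. \tag{19}
$$
For $m\ge3$, the integral of the right side is at most $C(K/R)^{1/10}K^{m-1}$. Take the $k$-th Fourier coefficient. Since $x^{-k}\le e$ and $\binom{k+m-1}k\ge K^{m-1}/C$, the theorem follows.

For $m=2$ we need slightly more decay when $K|\vartheta|\ge1$. Let $\beta=1-\frac14\sqrt{|\vartheta|/K}$, and add the points $\zeta_3=\zeta_1/\beta$ and $\zeta_4=\zeta_2/\beta$. Their distance to $D$ is at least $\sqrt{K|\vartheta|}/C$.

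Use the exponents $(s+\delta,s-\delta)$, with $s=(1,1,0,0)$, $\delta=(1,-1,t,-t)$ and $-1\le t\le0$. The value $t=0$ gives back $\mathcal M$. The quantity
$$
\Gamma(\delta,\delta)=\sum_{j\ge1}\frac{x^j}j(1-\cos j\vartheta)(1+t\beta^j)^2
$$
increases with $t$. Its total increase is at least
$$
\sum_{j\ge1}\frac{(x\beta)^j}j(1-\cos j\vartheta)=\log\frac{|1-x\beta e^{i\vartheta}|}{1-x\beta}\ge\frac12\log(K|\vartheta|)-C .
$$
Only the exponents at $\zeta_3$ and $\zeta_4$ vary along the path. Integrate (15) from $t=-1$, where we use the trivial bound $|\mathcal M|\le\mathcal M(s,s)$. At $t=0$ this yields
$$
|\mathcal M|\le Ce^{\Gamma(s,s)}\big((K|\vartheta|)^{-1/2}+(K|\vartheta|)^{-1/20}\big).
$$
Hence the left side of (19) is also at most $CK^2(1+K|\vartheta|)^{-1-1/20}$, for all $\vartheta$. The geometric mean of the two bounds has integral at most $C(K/R)^{1/20}K$, and we conclude as before. ∎

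## IV. Conclusions

At the edge of a lowest Landau level droplet, the dimensional reduction of 2D anyons selects the chiral Luttinger liquid. In contrast with the tight wave-guide of [1], the limit retains the statistics parameter. It appears in the exchange phase, in the current algebra, and in the particle and quasi-hole exponents. For Laughlin states this proves Wen's power law for the momentum distribution, without any assumption on the phase of the plasma.

We have not treated anharmonic traps or residual interactions, which would change the ground state, nor the spectral function for adding a particle. Theorem 4 identifies the singularity of the momentum distribution at its endpoint. It does not exclude further singularities at momenta of order one, which a crystal could produce. For that reason we make no claim on the pointwise decay of the unsmeared propagator on the circle $|z|=R$.
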